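\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theo}{Theorem}[section]
\newtheorem{proposition}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theo]{Definition}
\newtheorem*{remark}{Remark}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\diam}{diam}
\newcommand{\eps}{\varepsilon}
\newcommand{\A}{\mathcal A}

\title{Subexponential Decay of Groups Acting on Convex Metric Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

This paper concerns the norms of convolution operators on finitely generated groups. For a finitely supported function $f$ on a group $\Gamma$, let $\|f\|$ be the norm of convolution by $f$ on $\ell^2(\Gamma)$. Given a proper length $|\cdot|$ on $\Gamma$, the decay function is
\begin{equation}
\Psi(r)=\log\sup\big\{\|f\|/\|f\|_2\ :\ f\neq0,\ |g|\le r\text{ for all }g\in\supp f\big\}.
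\end{equation}
The group has \emph{rapid decay} if $\Psi(r)=O(\log r)$, and \emph{subexponential decay} if $\Psi(r)=o(r)$. Rapid decay holds for free groups \cite{Ha}, hyperbolic groups \cite{Jo,dH}, cocompact lattices in $SL_3$ \cite{RRS,La} and cubical groups \cite{CR}. It is an open problem for CAT(0) groups; see the survey \cite{Ch}, and \cite{KPT} for the weaker property. Recently Q.~Ma, S.~Tiwari and G.~Yu \cite{MTY} proved that $\Psi(r)\le Cr\sqrt{\log\log r/\log r}$ for CAT(0) groups of finite asymptotic Assouad--Nagata dimension. Property A has also just been established for CAT(0) groups \cite{LI}.

One would like to know how much of the theory of CAT(0) groups survives for closed manifolds without focal or conjugate points, see \cite{IK}. To our knowledge, neither subexponential decay nor property A was known for fundamental groups of closed manifolds without focal points. We prove both, in a more general setting.

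We call a metric space $(X,d)$ \emph{convex} if there is a continuous map $\sigma:X\times X\times[0,1]\to X$ such that, for all $x,y,z,t$,
\begin{equation}\label{convex}
d(\sigma(x,y,t),z)\le(1-t)\,d(x,z)+t\,d(y,z).
\end{equation}
Apart from continuity, this is Takahashi's definition \cite{Ta}. A complete simply connected manifold without focal points is convex, because its geodesics depend continuously on their endpoints and the distance to any point is a convex function \cite{Es}. The curvature of such a manifold may take both signs \cite{Gu}. Busemann spaces and spaces with a conical bicombing \cite{DL} are also convex.

Throughout the paper, $\Gamma$ acts properly and cocompactly by isometries on a proper convex metric space $X$. We fix $o\in X$ and set $|g|=d(o,go)$. The map $\sigma$ need not be equivariant, and no assumption is made on dimension.

\begin{theo}\label{main}
There is a constant $C$ with the following property. If $f$ is supported on at most $N$ elements of length at most $r$, where $N\ge16$ and $r\ge1$, then
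\[
\|f\|\le(2r)^C\,N^{C/\log\log N}\,\|f\|_2 .
\]
In particular $\Psi(r)=O(r/\log r)$, and $\Gamma$ has subexponential decay.
\end{theo}

For the powers of a fixed function we obtain a much smaller loss.

\begin{theo}\label{return}
Let $\mu$ be a finitely supported symmetric probability measure on $\Gamma$, with spectral radius $\rho=\|\mu\|$. There is a constant $C_\mu$ such that, for all $n\ge1$,
\[
\mu^{*2n}(e)\ge\rho^{2n}\exp(-C_\mu n^{1/3}).
\]
\end{theo}

\begin{theo}\label{exact}
The group $\Gamma$ has property A.
\end{theo}

\begin{remark}
Theorem \ref{main} falls short of rapid decay, which we do not prove even for CAT(0) groups. It is strong enough to show that finitely generated amenable subgroups have polynomial growth: the indicator function of $N$ elements of such a subgroup has $\|f\|=N$ and $\|f\|_2=\sqrt N$. Theorem \ref{return} appears to be new already for CAT(0) groups. We do not claim that the exponent $1/3$ is optimal.
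\end{remark}

From \cite[Lemma 2.2]{MTY} we take the following principle. If paths in $\Gamma$ carry equivariant labels, then the paths with a prescribed label define an operator of small Hilbert--Schmidt norm. In \cite{MTY} the labels are iterated midpoints, and they are controlled by CAT(0) comparison and by the dimension hypothesis. We have neither. In particular, the distance between two geodesics need not be convex, and we have no Lipschitz estimate for barycentres.

We choose the labels instead in intersections of balls. We then show that a reversible chain with a spectral gap produces a label near one fixed point of $X$ with a probability that is not too small. This is the main new step. It is related in spirit to Pach's selection theorem in Euclidean space \cite{Pa}. The point is found by minimizing an integral of distance functions, as in the barycentre construction of \cite[Section 4]{BCG}. Here the measure depends on the point itself, and is built in boundedly many stages.

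\section{Preliminaries}

Balls are closed. Unless stated otherwise, constants depend only on $X$, $o$ and the action, and the letter $C$ may change value from line to line.

Taking $z=x$ and $z=y$ in (\ref{convex}), we see that $\sigma(x,y,t)$ is at distance exactly $t\,d(x,y)$ from $x$ and $(1-t)\,d(x,y)$ from $y$. Hence $X$ is geodesic and $\Gamma$ is finitely generated. A ball of radius $R\ge1$ therefore contains $go$ for at most $e^{CR}$ elements $g$. Also, every ball containing $x$ and $y$ contains $\sigma(x,y,t)$. Properness and cocompactness give two further facts.
\begin{enumerate}
\item For each $\delta>0$ there is an integer $n(\delta)$ such that every ball of radius $2$ is a union of $n(\delta)$ sets of diameter at most $\delta$.
\item There is $\kappa$ such that $\#\{g\in\Gamma: gy\in B(x,1)\}\le\kappa$ for all $x,y\in X$.
\end{enumerate}
We fix once and for all
\begin{equation}\label{constants}
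J=n(1/2),\qquad\theta=\frac1{12J},\qquad\eps=\frac{\theta^{J+1}}{10}.
\end{equation}

\begin{lemma}\label{types}
There is an integer $M$ such that, for every $x\in X$, the space $X$ has a partition into at most $M$ sets, called the \emph{types at $x$}, with the following property. If $z,z'$ have the same type and $s,s'\in B(x,2)$, then
\[
d(s,z)-d(s',z)\le d(s,z')-d(s',z')+\eps .
\]
\end{lemma}

\begin{proof}
On $B(x,2)$ the function $\varphi_z=d(\cdot,z)-d(x,z)$ is $1$-Lipschitz with values in $[-2,2]$. Choose an $\eps/8$-dense subset of this ball with at most $n(\eps/8)$ points, and cut $[-2,2]$ into intervals of length at most $\eps/4$. The type of $z$ records which interval contains the value of $\varphi_z$ at each chosen point. If $z$ and $z'$ have the same type, then $|\varphi_z-\varphi_{z'}|\le\eps/2$ on $B(x,2)$.
\end{proof}

The next lemma provides a point which is a barycentre of its own measure. It is a form of Ky Fan's inequality \cite{Fa}.

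\begin{lemma}\label{barycentre}
Let $Z\subset X$ be a ball, and let $x\mapsto\nu^x$ be a continuous map from $Z$ to the nonnegative measures on a fixed finite subset of $X$. Then there is $x\in Z$ such that
\[
\int d(x,z)\,d\nu^x(z)\le\int d(s,z)\,d\nu^x(z)\qquad\text{for all }s\in Z .
\]
\end{lemma}

\begin{proof}
Set $\Phi(x,s)=\int(d(x,z)-d(s,z))\,d\nu^x(z)$, and suppose that the conclusion fails. By compactness there are $s_1,\dots,s_k\in Z$ such that $\sum_i\Phi(x,s_i)^+>0$ for all $x\in Z$. Dividing the vector $(\Phi(x,s_i)^+)_i$ by this sum defines a continuous map $\tau$ from $Z$ to the standard simplex.

We define maps in the other direction by $\beta_1=s_1$ and
\[
\beta_j(t_1,\dots,t_j)=\sigma\Big(\beta_{j-1}\Big(\frac{t_1}{1-t_j},\dots,\frac{t_{j-1}}{1-t_j}\Big),s_j,t_j\Big),
\]
with $\beta_j=s_j$ when $t_j=1$. They take values in $Z$. They are continuous, including at $t_j=1$, because $d(\beta_j(t),s_j)\le(1-t_j)\diam Z$. By (\ref{convex}),
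\[
d(\beta_k(t),z)\le\sum_it_i\,d(s_i,z)\qquad\text{for all }z\in X.
\]
Brouwer's theorem gives $t$ such that $t=\tau(x)$, where $x=\beta_k(t)$. The last inequality yields $\sum_it_i\Phi(x,s_i)\le0$, whereas this sum is positive by the definition of $\tau$.
\end{proof}

\section{The hull of a path}

We attach to each path in $\Gamma$ a subset of $X$ of polynomial size, which will replace its convex hull. Put $k_0=JM$.

\begin{lemma}\label{enlarge}
Let $Y\subset X$ be finite and nonempty, and let $D=\max(1,\diam Y)$. There is a set $Y^+\supset Y$ with $\diam Y^+\le7D$ and $\#Y^+\le(5D\,\#Y/\eps)^{k_0}$ which has the following property. For all $x\in X$ and $z_1,\dots,z_{k_0}\in Y$, some $y\in Y^+$ satisfies
\[
d(y,z_i)\le d(x,z_i)+\eps\qquad(1\le i\le k_0).
\]
\end{lemma}

\begin{proof}
Consider all choices of $z_1,\dots,z_{k_0}\in Y$ and of radii $r_1,\dots,r_{k_0}\in\eps\mathbb Z\cap[0,3D]$. Whenever $\bigcap_iB(z_i,r_i)$ is nonempty, add one of its points to $Y$. The resulting set $Y^+$ satisfies the two bounds.

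Now let $x$ and the $z_i$ be given. If $d(x,z_i)\ge D$ for all $i$, take $y=z_1$. Otherwise all the $d(x,z_i)$ are at most $2D$. Round them up to multiples $r_i$ of $\eps$. The corresponding intersection contains $x$, so it contains a point $y$ of $Y^+$.
\end{proof}

A \emph{path} of length $w\ge0$ is a sequence $\gamma=(g_0,\dots,g_w)$ in $\Gamma$. Its \emph{steps} are the numbers $|g_i^{-1}g_{i+1}|$. A \emph{subpath} is a nonempty block of consecutive terms. The group acts freely on paths by left translation.

\begin{definition}
Set $H_0(\gamma)=\{g_0o,\dots,g_wo\}$ and
\begin{equation}\label{hull}
H_{j+1}(\gamma)=\Big(\bigcup_{\gamma'\text{ subpath of }\gamma}H_j(\gamma')\Big)^+ .
\end{equation}
The choices in Lemma \ref{enlarge} are made for paths starting at $e$ and then translated, so that $H_j(g\gamma)=gH_j(\gamma)$. The \emph{hull} of $\gamma$ is $H(\gamma)=H_{J+1}(\gamma)$.
\end{definition}

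Thus $H_i(\gamma')\subset H_j(\gamma)$ whenever $i<j$ and $\gamma'$ is a subpath of $\gamma$.

\begin{lemma}\label{size}
Let $w,r\ge1$. If $\gamma$ has length at most $w$ and steps at most $r$, then
\[
\diam H(\gamma)\le Cwr,\qquad \#H(\gamma)\le(2wr)^C .
\]
\end{lemma}

\begin{proof}
Such bounds hold for $H_0$. Suppose that they hold for $H_j$ with a constant $C$. There are at most $(w+1)^2$ subpaths $\gamma'$, and each $H_j(\gamma')$ meets $H_0(\gamma)$. So the union in (\ref{hull}) has diameter at most $(2C+1)wr$ and at most $(w+1)^2(2wr)^C$ points. Lemma \ref{enlarge} gives the bounds for $H_{j+1}$ with a larger constant, and the induction has only $J+1$ steps.
\end{proof}

\section{Reversible chains and barycentres}

Let $q\ge1$ be an integer. A \emph{$q$-chain} is a Markov kernel $P$ on a finite set $V\subset\Gamma$, reversible for a positive probability measure $\pi$, whose spectrum on the orthogonal complement of the constants in $L^2(\pi)$ lies in $[0,2^{-1/q^2}]$. Its trajectories are paths in $\Gamma$. In this section we show that their hulls accumulate at one place.

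\begin{proposition}\label{selection}
There is a constant $c\ge2$, which we take to be a power of $2$, with the following property. For every $q$-chain there is $x\in X$ such that, for every $w\ge cq$, the stationary trajectory $\gamma$ of length $w$ satisfies
\[
\mathbb P\big(H(\gamma)\cap B(x,1)\ne\emptyset\big)\ge e^{-cq}.
\]
\end{proposition}

We fix a $q$-chain until the end of the section. No constant below depends on the chain or on $q$.

\subsection{Accessible families of paths}

\begin{definition}
Let $b$ be a positive integer. A family $\A$ of paths is \emph{$b$-accessible from $v\in V$} if, with probability at least $e^{-bq}$, the trajectory of length $bq$ issued from $v$ has a subpath in $\A$. It is \emph{$(b,\alpha)$-accessible} if the set of such $v$ has measure at least $\alpha$.
\end{definition}

Both properties persist when $b$ increases. The spectral gap allows a single trajectory to run through several accessible families.

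\begin{lemma}\label{concatenation}
Given $b$, $k$ and $\alpha\in(0,1)$, there is $b'$ such that the following holds. If $\A_1,\dots,\A_k$ are $(b,\alpha)$-accessible, then the family of paths having a subpath in every $\A_i$ is $(b',1-\alpha/2)$-accessible.
\end{lemma}

\begin{proof}
We use induction on $k$, the case $k=0$ being trivial. Suppose that the family associated with $\A_1,\dots,\A_{k-1}$ is $b_1$-accessible from every point of a set $G$ with $\pi(G)\ge1-\alpha/2$. Let $A$ be the set of points of $G$ from which $\A_k$ is $b$-accessible. Then $\pi(A)\ge\alpha/2$.

Let $Q(v,v')$ be the probability that the trajectory of length $bq$ issued from $v$ has a subpath in $\A_k$ and ends at $v'$. With $p=e^{-bq}$, we have $Q1\ge p$ on $A$. By reversibility, the adjoint $Q^*$ in $L^2(\pi)$ satisfies $0\le Q^*\le P^{bq}$ entrywise. Set
\[
A'=\{v\in A:\ QQ^*1_A(v)<\alpha p^2/4\}.
\]
Then
\[
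\frac{\alpha p^2}4\,\pi(A')\ge\langle1_{A'},QQ^*1_{A'}\rangle=\|Q^*1_{A'}\|^2\ge\langle1_{A'},Q1\rangle^2\ge p^2\pi(A')^2 .
\]
Hence $B=A\setminus A'$ has measure at least $\alpha/4$. On $B$ we have $QP^{bq}1_G\ge\alpha p^2/4$. In other words, a trajectory issued from $B$ runs through a member of $\A_k$ and is in $G$ at time $2bq$ with probability at least $\alpha p^2/4$.

By Lemma \ref{crossing} of the appendix, there is $b_2=b_2(\alpha)$ such that, from all points outside a set of measure $\alpha/4$, the chain reaches $B$ within $b_2q$ steps with probability at least $e^{-b_2q}$. We apply the strong Markov property at the first visit to $B$, and again $2bq$ steps later. From these starting points, all $k$ families are traversed within $(b_2+2b+b_1)q$ steps with probability at least $\frac\alpha4e^{-(b_2+2b+b_1)q}$. Since $q\ge1$, any integer $b'\ge b_2+2b+b_1+\log(4/\alpha)$ works.
\end{proof}

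\subsection{Construction of the measures $\nu_j^x$}

Choose $R$ with $Vo\subset B(o,R)$. Set $Z=B(o,4R+1)$ and $\alpha=\eps/M$. For $E\subset X$, let $\A_j(E)$ be the family of paths $\gamma$ such that $H_j(\gamma)$ meets $E$. When $d(x,y)>1$, write
\[
s_x(y)=\sigma\big(x,y,1/d(x,y)\big).
\]
This point is at distance $1$ from $x$ and at distance $d(x,y)-1$ from $y$.

\begin{lemma}\label{measures}
For $0\le j\le J$ there are a constant $c_j$ and a continuous map $x\mapsto\nu_j^x$, from $Z$ to the probability measures on a finite subset of $X$, such that:

(i) if $\nu_j^x(E)\ge\alpha$, then $\A_j(E)$ is $(c_j,\alpha/4)$-accessible;

(ii) if $i<j$, $y\in\supp\nu_j^x$ and $d(x,y)>1$, then
\[
\int\big(d(s_x(y),z)-d(x,z)\big)^+\,d\nu_i^x(z)\le5\eps .
\]
\end{lemma}

\begin{proof}
Let $\nu_0^x$ be the image of $\pi$ under $g\mapsto go$. Then (i) holds with $c_0=1$, by considering subpaths of length zero. Suppose that the measures of index $i<j$ have been constructed. We first work at a fixed point $x_0\in Z$.

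Call a pair $(i,E)$ \emph{heavy} if $i<j$, $E$ is a type at $x_0$, and $\nu_i^{x_0}(E)\ge\alpha$. There are at most $JM=k_0$ heavy pairs. Call a path \emph{good} if it has a subpath in $\A_i(E)$ for every heavy pair. By (i) and Lemma \ref{concatenation}, there are a constant $b'$, independent of $x_0$, and a set $G$ with $\pi(G)\ge1/2$ such that, from each $v\in G$, the trajectory of length $b'q$ is good with probability at least $e^{-b'q}$.

Let $\gamma$ be good. The union from which $H_j(\gamma)$ is built in (\ref{hull}) contains a point $z_E$ of every type $E$ occurring in a heavy pair. By Lemma \ref{enlarge} we can choose $y(\gamma)\in H_j(\gamma)$ such that, for all these types,
\begin{equation}\label{child}
d(y(\gamma),z_E)\le d(x_0,z_E)+\eps .
\end{equation}
Now draw $v$ according to $\pi$ conditioned on $G$. Given $v$, draw a trajectory $\gamma$ of length $b'q$ issued from $v$, conditioned to be good. Let $\mu^{x_0}$ be the law of $y(\gamma)$. It has finite support.

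Suppose that $\mu^{x_0}(E)\ge\alpha$ for some $E\subset X$. The points $v\in G$ for which $y(\gamma)\in E$ has conditional probability at least $\alpha/2$ then have measure at least $\pi(G)\alpha/2\ge\alpha/4$. So $\mu^{x_0}$ satisfies (i), with $c_j=b'+\lceil\log(2/\alpha)\rceil$.

It remains to make the construction continuous. The sets
\[
U(x_0)=\big\{x\in Z:\ d(x,x_0)<\eps\ \text{ and }\ \|\nu_i^x-\nu_i^{x_0}\|_1<\eps\text{ for all }i<j\big\}
\]
form an open cover of $Z$. Take a finite subcover and a subordinate partition of unity $(\chi_{x_0})$, and put $\nu_j^x=\sum\chi_{x_0}(x)\,\mu^{x_0}$. If $\nu_j^x(E)\ge\alpha$, then $\mu^{x_0}(E)\ge\alpha$ for some $x_0$. Hence (i) holds.

To check (ii), write $y=y(\gamma)$ for a good path $\gamma$ associated with some $x_0$ such that $x\in U(x_0)$. Let $s=s_x(y)$ and let $(i,E)$ be heavy. By (\ref{child}) we have $d(y,z_E)\le d(x,z_E)+2\eps$, so (\ref{convex}) gives $d(s,z_E)\le d(x,z_E)+2\eps$. Since $s$ and $x$ lie in $B(x_0,2)$, Lemma \ref{types} gives
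\[
d(s,z)-d(x,z)\le3\eps\qquad\text{for all }z\in E .
\]
The types $E$ for which $(i,E)$ is not heavy have total $\nu_i^{x_0}$-measure at most $M\alpha=\eps$, hence total $\nu_i^x$-measure at most $2\eps$. On them the integrand in (ii) is at most $1$. This proves (ii).
\end{proof}

\begin{proof}[Proof of Proposition \ref{selection}]
Apply Lemma \ref{barycentre} to $\nu^x=\sum_{j=0}^J\theta^j\nu_j^x$. We obtain $x\in Z$ such that, writing $\nu_j=\nu_j^x$,
\begin{equation}\label{balance}
\sum_{j=0}^J\theta^j\int\big(d(s,z)-d(x,z)\big)\,d\nu_j(z)\ge0\qquad\text{for all }s\in Z .
\end{equation}
For $s=o$, the term $j=0$ is at most $2R-d(o,x)$, and the other terms add up to at most $d(o,x)/2$. Thus $d(o,x)\le4R$ and $B(x,1)\subset Z$.

We claim that $\nu_j(B(x,1))\ge\alpha$ for some $j$. Assume the contrary. Let $y\in\supp\nu_j$ with $d(x,y)>1$, and put
\[
\varphi(z)=d(s_x(y),z)-d(x,z)\in[-1,1].
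\]
For $i<j$, inequality (\ref{balance}) and Lemma \ref{measures}(ii) give
\[
\theta^i\int\varphi^-\,d\nu_i\le\sum_{l<j}\theta^l\int\varphi^+\,d\nu_l+\sum_{l\ge j}\theta^l\le10\eps+2\theta^j .
\]
By (\ref{constants}), it follows that $\int\varphi^-\,d\nu_i\le3\theta$. If $d(x,z)>1$ and $d(s_x(z),s_x(y))\le1/2$, then $\varphi(z)\le-1/2$. Therefore
\[
\nu_i\big\{z\notin B(x,1):\ d(s_x(z),s_x(y))\le\tfrac12\big\}\le6\theta=\frac1{2J}.
\]
We can now choose $y_J,y_{J-1},\dots,y_0$ in this order, with $y_i\in\supp\nu_i\setminus B(x,1)$, so that the points $s_x(y_i)$ are at mutual distances greater than $1/2$. Indeed, at stage $i$ the excluded set has $\nu_i$-measure at most $\alpha+1/2<1$. But among $J+1$ points of $B(x,2)$, two are within distance $1/2$, by the definition of $J$. This contradiction proves the claim.

By Lemma \ref{measures}(i), for every $w\ge c_jq$ the stationary trajectory $\gamma$ of length $w$ has a subpath in $\A_j(B(x,1))$ with probability at least $\frac\alpha4e^{-c_jq}$. In that event $H(\gamma)$ meets $B(x,1)$. It suffices to take $c\ge\max_jc_j+\log(4/\alpha)$.
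\end{proof}

\section{Ground states and convolution norms}

For a matrix $T$ indexed by a subset of $\Gamma$, let $T_V$ denote its restriction to $V\times V$. The \emph{weight} of a path is $T(\gamma)=\prod_iT(g_i,g_{i+1})$. We first pass from chains to matrices. The extremal choice used for this is a spectral version of the familiar way of finding an expander inside a graph.

\begin{proposition}\label{matrix}
Let $T\neq0$ be a symmetric positive semidefinite matrix with nonnegative entries, indexed by a finite set $W\subset\Gamma$. Let $q\ge1$ and $w\ge cq$ be integers. For $x\in X$, let $K_x(g,g')$ be the total weight of the paths of length $w$ in $W$ from $g$ to $g'$ whose hull meets $B(x,1)$. Then, for some $x\in X$,
\[
\|K_x\|\ge e^{-cq}\,\|T\|^w\,(\#W)^{-w/q^2}.
\]
\end{proposition}

\begin{proof}
Choose a nonempty $V\subset W$ maximizing $\|T_V\|(\#V)^{-1/q^2}$, and let $\lambda=\|T_V\|$. Then $\lambda\ge\|T\|(\#W)^{-1/q^2}$. By the Perron--Frobenius theorem, $T_V$ has a nonnegative unit eigenvector $\xi$ with eigenvalue $\lambda$. It is positive on $V$, since otherwise its support would contradict maximality.

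Let $\eta\perp\xi$ be a real eigenvector of $T_V$, with eigenvalue $\lambda'\ge0$. It takes both signs. Replacing $\eta$ by $-\eta$ if necessary, we may assume that $V'=\{\eta>0\}$ has at most $\#V/2$ elements. On $V'$ we have $T_{V'}\eta^+\ge\lambda'\eta^+$. Together with maximality, this gives
\[
\lambda'\le\|T_{V'}\|\le2^{-1/q^2}\lambda .
\]
Hence $P(v,v')=T(v,v')\xi(v')/(\lambda\xi(v))$ is a $q$-chain, with $\pi=\xi^2$. Its stationary trajectory equals $\gamma=(g_0,\dots,g_w)$ with probability $\lambda^{-w}\xi(g_0)T(\gamma)\xi(g_w)$. For the point $x$ of Proposition \ref{selection}, we get $\langle\xi,K_x\xi\rangle\ge\lambda^we^{-cq}$.
\end{proof}

From now on, $u$ is a function of the form $f^**f$, where $f\ge0$ is finitely supported, $\|f\|=1$ and $f^*(g)=f(g^{-1})$. Let $r\ge1$ bound the lengths of the elements of $\supp u$. The matrix $T(g,g')=u(g^{-1}g')$ is symmetric and positive semidefinite. It has norm $1$, nonnegative entries and a positive diagonal. Set
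\[
a_n=-\log\|u^{*n}\|_2,\qquad V_n=\supp u^{*n}.
\]
We have $e^{-2a_n}=\int t^{2n}d\omega(t)$, where $\omega$ is the spectral measure of $T$ at $\delta_e$. Its support lies in $[0,1]$ and contains $1$, because $T$ commutes with left translations. So $(a_n)$ is nondecreasing and concave, $a_0=0$, and $a_n/n\to0$. Since $Tu^{*(n-1)}=u^{*n}$ and $V_{n-1}\subset V_n$, we also have
\begin{equation}\label{rayleigh}
-\log\|T_{V_n}\|\le a_n-a_{n-1}\le a_n/n .
\end{equation}

\begin{proposition}\label{inequality}
There is a constant $C_0\ge1$ such that, for every nonempty finite $V\subset\Gamma$ and all integers $k\ge1$ and $m\ge c$,
\[
a_{km}\le-km\log\|T_V\|+C_0\Big(\frac{\log\#V}m+m+\log(2kr)\Big).
\]
\end{proposition}

\begin{proof}
The matrix $(T^k)_V$ dominates $(T_V)^k$ entrywise. Apply Proposition \ref{matrix} to $(T^k)_V$, with $w=m$ and $q=\lfloor m/c\rfloor\ge m/(2c)$. The resulting matrix $K=K_x$ satisfies
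\begin{equation}\label{lower}
\|K\|\ge e^{-m}\,\|T_V\|^{km}\,(\#V)^{-4c^2/m}.
\end{equation}
For the upper bound we argue as in \cite[Lemma 2.2]{MTY}. Extend $K$ by zero to $\Gamma\times\Gamma$. Clearly $K(g,gg')\le u^{*km}(g')$. A path from $g$ to $gg'$ has the form $g\gamma$, where $\gamma$ goes from $e$ to $g'$ and has the same weight for $T^k$. If this weight is nonzero, the steps of $\gamma$ are at most $kr$. By Lemma \ref{size}, the set $H(g\gamma)=gH(\gamma)$ then meets $B(x,1)$ for at most $\kappa(2mkr)^C$ elements $g$. Hence
\[
\sum_gK(g,gg')\le\kappa(2mkr)^Cu^{*km}(g'),
\]
and therefore
\[
\|K\|^2\le\sum_{g,g'}K(g,gg')^2\le\kappa(2mkr)^Ce^{-2a_{km}} .
\]
Comparing with (\ref{lower}) and taking logarithms gives the result.
\end{proof}

\section{Proof of the main theorems}

The first term in Proposition \ref{inequality} carries no multiplicative constant, so the inequality can be iterated over dyadic scales. We begin with the resulting bound, and then prove the three theorems in order. Put
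\[
h=\max(c,\log\#\supp u),\qquad\ell=\log(2r),
\]
so that $\log\#V_n\le nh$.

\begin{lemma}\label{apriori}
There is a constant $C_1$ such that $a_n\le C_1(h+\sqrt{nh}+\ell)$ for all $n\ge1$.
\end{lemma}

\begin{proof}
By monotonicity we may assume that $n$ is a power of $2$ and that $n\ge c$. Let $m$ be the largest power of $2$ not exceeding $\min(n,\sqrt{nh})$. Then $m\ge c$. Apply Proposition \ref{inequality} with $k=n/m$ and $V=V_{2n}$. We have $2nh/m\le4(h+\sqrt{nh})$, while $m$ and $\log k$ are at most $\sqrt{nh}$. By (\ref{rayleigh}),
\[
a_n\le\tfrac12a_{2n}+6C_0\big(h+\sqrt{nh}+\ell\big).
\]
We iterate this inequality. The error terms form convergent geometric series, and $2^{-j}a_{2^jn}$ tends to $0$.
\end{proof}

\begin{proposition}\label{first}
We have $a_1\le C(\ell+h/\log h)$.
\end{proposition}

\begin{proof}
Since $1=\|u\|\le\|u\|_1\le e^{h/2}\|u\|_2$, we have $a_1\le h/2$. We may therefore assume that $h$ exceeds any given constant. We may also assume that $a_1\ge8C_0\ell$ and $a_1\ge h^{3/4}$, as otherwise there is nothing to prove. Then $\ell\le h$. With $C_2=\max(3C_1,4C_0)$, Lemma \ref{apriori} gives $a_n\le C_2h$ for $n\le h$.

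Let $c\le n\le h^{1/4}$ and $m=\lceil C_2nh/a_n\rceil$. Then
\[
n\le m\le\frac{2C_2nh}{a_n}\le2C_2\sqrt h .
\]
Proposition \ref{inequality}, with $k=1$ and $V=V_n$, and (\ref{rayleigh}) give
\[
a_n\le a_m\le m(a_n-a_{n-1})+\frac{C_0nh}m+C_0m+C_0\ell .
\]
For large $h$, the last three terms are at most $a_n/4$, $a_n/8$ and $a_n/8$ respectively. Hence
\[
a_n-a_{n-1}\ge\frac{a_n}{2m}\ge\frac{a_n^2}{4C_2nh},
\qquad\text{so that}\qquad
\frac1{a_{n-1}}-\frac1{a_n}\ge\frac1{4C_2nh}.
\]
Summing over $c\le n\le h^{1/4}$ gives $1/a_1\ge\log(h^{1/4}/c)/(4C_2h)$, as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Replacing $f$ by its absolute value preserves $\|f\|_2$ and does not decrease $\|f\|$. So we may assume that $f\ge0$ and $\|f\|=1$. The function $u=f^**f$ is supported on at most $N^2$ elements of length at most $2r$, and $\|u\|_2\le\|f\|_2$. By Proposition \ref{first},
\[
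\log\frac{\|f\|}{\|f\|_2}\le a_1\le C\Big(\log(2r)+\frac{\log N}{\log\log N}\Big).
\]
The bound on $\Psi$ follows because one can always take $N=\lceil e^{Cr}\rceil$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{return}]
Here constants may depend on $\mu$. Take $u=\mu^{*2}/\rho^2$. The sequence $\mu^{*2n}(e)/\rho^{2n}$ is nonincreasing, so its $n$-th term is at least $\mu^{*4n}(e)/\rho^{4n}=e^{-2a_n}$. It is thus enough to prove that $a_n\le Cn^{1/3}$ when $n$ is a large power of $2$.

We use Carne's formula \cite{Ca}: $t^n=\mathbb E\,\mathsf T_{|S_n|}(t)$, where $S_n$ is simple random walk on $\mathbb Z$ and $\mathsf T_j(\cos\phi)=\cos j\phi$. Let
\[
R=\big\lceil\sqrt{2n(a_n+3)}\,\big\rceil,\qquad V=V_R .
\]
The vectors $\mathsf T_j(T)\delta_e$ and $\mathsf T_j(T_V)\delta_e$ have norm at most $1$, and they coincide for $j\le R$. Hence
\[
\|T^n\delta_e-(T_V)^n\delta_e\|_2\le2\,\mathbb P(|S_n|>R)\le4e^{-R^2/2n}\le\tfrac12e^{-a_n},
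\]
and so $\|T_V\|^n\ge e^{-a_n-1}$.

Let $m$ be the largest power of $2$ not exceeding $\sqrt R$. Lemma \ref{apriori} gives $a_n\le C\sqrt n$, so $c\le m\le n/2$ for large $n$. Proposition \ref{inequality}, with $k=n/(2m)$, and Young's inequality give
\[
a_{n/2}\le\tfrac12a_n+C\big(n(a_n+3)\big)^{1/4}\le\tfrac35a_n+Cn^{1/3}.
\]
By iteration,
\[
a_n\le\big(\tfrac35\big)^ja_{2^jn}+Cn^{1/3}\sum_{i<j}\big(\tfrac35\,2^{1/3}\big)^i .
\]
The series converges. The first term tends to $0$, because $\frac35\sqrt2<1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{exact}]
We use the following theorem of Elek \cite{El}. A graph of bounded degree has property A if, for each $\delta>0$, there is $k$ such that every nonempty finite subgraph $L$ contains a nonempty set $E$ of at most $k$ vertices with at most $\delta\,\#E$ edges of $L$ leaving it.

Fix a finite symmetric generating set $S$, on which constants may now depend, and let $L$ be a finite subgraph of the Cayley graph. In this proof we set $T=I-\Delta_L/(2\,\#S)$, where $\Delta_L$ is the graph Laplacian of $L$. This matrix is symmetric, stochastic and positive semidefinite, and its diagonal entries are at least $1/2$. Let $L(x,R)$ be the set of vertices $g$ of $L$ with $go\in B(x,R)$, and put
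\[
\eta(R)=-\log\max_{x\in X}\|T_{L(x,R)}\| .
\]
Apply Proposition \ref{matrix} to a restriction of $T$ which attains this maximum. Its index set has at most $e^{CR}$ elements. By Lemma \ref{size}, the paths contributing to $K_x$ lie in $L(x,C_3w)$ for a constant $C_3$. Take $w=\lfloor R/(2C_3)\rfloor$ and $q=\lceil R^{2/3}\rceil$. This is allowed as soon as $R$ exceeds a constant independent of $L$. Then $\|K_x\|\le e^{-w\eta(R/2)}$, and therefore
\[
\eta(R/2)\le\eta(R)+\frac{CR}{q^2}+\frac{cq}w\le\eta(R)+CR^{-1/3}.
\]
Since $L$ is finite, $\eta$ eventually vanishes. Summing over dyadic radii gives $\eta(R)\le CR^{-1/3}$ for large $R$, uniformly in $L$.

Thus some $L(x,R)$ has first Dirichlet eigenvalue at most $CR^{-1/3}$ in $L$. By Cheeger's inequality it contains a nonempty set $E$ with at most $CR^{-1/6}\,\#E$ edges of $L$ leaving it. As $\#E\le e^{CR}$, Elek's criterion is satisfied.
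\end{proof}

\section{Appendix}

Chebyshev polynomials are a classical tool for bounding distances in a graph by the inverse square root of its spectral gap, see \cite{CFM}. The proof of Lemma \ref{concatenation} uses the following version, which also bounds from below the probability of making the journey.

\begin{lemma}\label{crossing}
For each $\alpha\in(0,1)$ there is an integer $b$ with the following property. Consider a $q$-chain and a set $B$ with $\pi(B)\ge\alpha$. From every point outside a set of measure less than $\alpha$, the chain visits $B$ within $bq$ steps with probability at least $e^{-bq}$.
\end{lemma}

\begin{proof}
Choose an integer $b_0\ge1$ with $\cosh b_0\ge2/\alpha^2$. Put $m=b_0q$ and $F(t)=\mathsf T_m(2^{1/q^2}t)$. Then $|F|\le1$ on $[0,2^{-1/q^2}]$. Moreover
\[
2^{1/q^2}\ge1+\frac{\log2}{q^2}\ge\cosh\frac1q,
\]
so $F(1)\ge\cosh b_0$. Let $A$ be any set with $\pi(A)\ge\alpha$. Separating the constant parts of $1_A$ and $1_B$, we obtain
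\[
\langle1_A,F(P)1_B\rangle\ge F(1)\,\pi(A)\,\pi(B)-1\ge1 .
\]
By the recurrence $\mathsf T_{j+1}(t)=2t\,\mathsf T_j(t)-\mathsf T_{j-1}(t)$, the absolute values of the coefficients of $\mathsf T_m$ add up to at most $3^m$. Those of $F$ therefore add up to at most $6^m$. Hence $\langle1_A,P^k1_B\rangle\ge6^{-m}$ for some $k\le m$, and some $v\in A$ satisfies $P^k1_B(v)\ge e^{-2m}$.

So, with $b=2b_0$, every set of measure at least $\alpha$ contains a point with the required property. The remaining points form a set of measure less than $\alpha$.
\end{proof}

\begin{thebibliography}{MTY}
\bibitem[BCG]{BCG} G. Besson, G. Courtois, S. Gallot, \emph{Uniform growth of groups acting on Cartan--Hadamard spaces}, J. Eur. Math. Soc. 13 (2011).
\bibitem[Ca]{Ca} T. K. Carne, \emph{A transmutation formula for Markov chains}, Bull. Sci. Math. 109 (1985).
\bibitem[Ch]{Ch} I. Chatterji, \emph{Introduction to the Rapid Decay property}, arXiv:1604.06387.
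\bibitem[CR]{CR} I. Chatterji, K. Ruane, \emph{Some geometric groups with rapid decay}, Geom. Funct. Anal. 15 (2005).
\bibitem[CFM]{CFM} F. Chung, V. Faber, T. Manteuffel, \emph{An upper bound on the diameter of a graph from eigenvalues associated with its Laplacian}, SIAM J. Discrete Math. 7 (1994).
\bibitem[DL]{DL} D. Descombes, U. Lang, \emph{Convex geodesic bicombings and hyperbolicity}, Geom. Dedicata 177 (2015).
\bibitem[El]{El} G. Elek, \emph{Uniform local amenability implies Property A}, Proc. Amer. Math. Soc. 149 (2021).
\bibitem[Es]{Es} J.-H. Eschenburg, \emph{Horospheres and the stable part of the geodesic flow}, Math. Z. 153 (1977).
\bibitem[Fa]{Fa} K. Fan, \emph{A minimax inequality and applications}, in Inequalities III, Academic Press, 1972.
\bibitem[Gu]{Gu} R. Gulliver, \emph{On the variety of manifolds without conjugate points}, Trans. Amer. Math. Soc. 210 (1975).
\bibitem[Ha]{Ha} U. Haagerup, \emph{An example of a non nuclear $C^*$-algebra, which has the metric approximation property}, Invent. Math. 50 (1979).
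\bibitem[dH]{dH} P. de la Harpe, \emph{Groupes hyperboliques, alg\`ebres d'op\'erateurs et un th\'eor\`eme de Jolissaint}, C. R. Acad. Sci. Paris 307 (1988).
\bibitem[IK]{IK} S. Ivanov, V. Kapovitch, \emph{Manifolds without conjugate points and their fundamental groups}, J. Differential Geom. 96 (2014).
\bibitem[Jo]{Jo} P. Jolissaint, \emph{Rapidly decreasing functions in reduced $C^*$-algebras of groups}, Trans. Amer. Math. Soc. 317 (1990).
\bibitem[KPT]{KPT} S. Kunnawalkam Elayavalli, G. Patchell, L. Teryoshin, \emph{Some remarks on decay in countable groups and amalgamated free products}, arXiv:2509.08754.
\bibitem[La]{La} V. Lafforgue, \emph{A proof of property (RD) for cocompact lattices of $SL(3,\mathbb R)$ and $SL(3,\mathbb C)$}, J. Lie Theory 10 (2000).
\bibitem[LI]{LI} \emph{Linear isoperimetric inequalities in cocompact Hadamard spaces}, preprint, arXiv:2612.22848.
\bibitem[MTY]{MTY} Q. Ma, S. Tiwari, G. Yu, \emph{Decay rate and the Baum--Connes conjecture for high rank cocompact lattices}, arXiv:2612.24252.
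\bibitem[Pa]{Pa} J. Pach, \emph{A Tverberg-type result on multicolored simplices}, Comput. Geom. 10 (1998).
\bibitem[RRS]{RRS} J. Ramagge, G. Robertson, T. Steger, \emph{A Haagerup inequality for $\tilde A_1\times\tilde A_1$ and $\tilde A_2$ buildings}, Geom. Funct. Anal. 8 (1998).
\bibitem[Ta]{Ta} W. Takahashi, \emph{A convexity in metric space and nonexpansive mappings, I}, K\=odai Math. Sem. Rep. 22 (1970).
\end{thebibliography}

\end{document}
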